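# Weak approximation of Sobolev mappings and the large-scale geometry of the fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a combable group of finite Assouad–Nagata dimension. We prove that the Hang–Lin conjecture on the weak density of smooth maps in $W^{1,2}(\mathcal M,\mathcal N)$ holds for all targets with fundamental group $\Gamma$ if and only if the asymptotic rank of $\Gamma$ is at most $2$. The same holds for every integer exponent $p\ge2$, with threshold $p$, among targets with $(p-1)$-connected universal cover. We also solve the weak approximation problem in $W^{1,2}$ for every closed three-dimensional target. In the orientable case, an analytical obstruction occurs exactly for the nontrivial connected sums with a Euclidean, Nil or Sol summand.

## 1. Introduction

### 1.1. The weak approximation problem

Let $\mathcal M$ and $\mathcal N$ be compact connected Riemannian manifolds, with $\mathcal N$ closed, and let $p\geq 2$ be an integer. Write $\mathcal E(u)=\int|Du|^p$. The relaxed energy $\mathcal E_{\rm rel}(u)$ of $u\in W^{1,p}(\mathcal M,\mathcal N)$ is the infimum of $\liminf\mathcal E(u_k)$ over sequences of smooth maps $u_k\colon\mathcal M\to\mathcal N$ converging to $u$ almost everywhere. The maps for which it is finite form the set $H^{1,p}_W(\mathcal M,\mathcal N)$. We study when
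$$H^{1,p}_W(\mathcal M,\mathcal N)=W^{1,p}(\mathcal M,\mathcal N).\tag{1.1}$$

Hang and Lin [HL2] found a necessary condition on the skeleta of $\mathcal M$, which does not depend on the cell decomposition:
$$\text{for every continuous } f\colon\mathcal M^p\to\mathcal N,\ \ f|_{\mathcal M^{p-1}}\text{ extends continuously to }\mathcal M.\tag{1.2}$$
They conjectured that it is sufficient. By a theorem of Hajłasz [Haj], this is so when $\mathcal N$ is $(p-1)$-connected.

Bethuel [B2] disproved the conjecture for $p=3$ and $\mathcal N=\mathbb S^2$. Detaille and Van Schaftingen [DVS] then found counterexamples for every $p\ge2$, among them $\mathbb T^{p+1}\#\mathbb T^{p+1}$. Thus the positive statements for $p=2$ in [PR, Ha] need a restriction on the target, and we do not use them. More recently, Canevari and Orlandi [CO] characterized the individual elements of $H^{1,p}_W$ on domains of dimension $p+1$, when $\pi_1(\mathcal N)$ acts trivially on $\pi_p(\mathcal N)$.

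Our aim is to decide which targets satisfy the conjecture. We call $\mathcal N$

- *$p$-unobstructed* if (1.1) holds for every closed $\mathcal M$ satisfying (1.2);
- *$p$-obstructed* if (1.1) fails for every $\mathcal M$ with $\dim\mathcal M>p$.

In the first case (1.1) holds on spheres, and hence on balls by reflection. To isolate the role of the fundamental group, we assume throughout that
$$\pi_j(\mathcal N)=0\quad\text{for }2\le j\le p-1.\tag{1.3}$$
For the Dirichlet energy, $p=2$, this is no restriction.

### 1.2. The rank of the fundamental group

Let $\Gamma$ be a finitely generated group with a word metric.

- It is *combable* if there is a Lipschitz map $c\colon\Gamma\times\mathbb N\to\Gamma$ with $c(\gamma,0)=1$ and $c(\gamma,k)=\gamma$ for $k\ge C\,d(1,\gamma)$.
- It has *finite Assouad–Nagata dimension* if, for some $C$ and every $r\ge1$, it is covered by sets of diameter at most $Cr$, no more than $C$ of which meet any ball of radius $r$.
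- Its *asymptotic rank* $\operatorname{rk}\Gamma$ is the supremum of those $k$ for which some asymptotic cone of $\Gamma$ contains a bi-Lipschitz image of a compact subset of $\mathbb R^k$ of positive measure. For a CAT(0) group it is the largest dimension of a flat [We].

**Theorem 1.1.** *Let $p\ge2$ be an integer, and let $\Gamma$ be a combable group of finite Assouad–Nagata dimension.*

1. *If $\operatorname{rk}\Gamma\le p$, every closed manifold with fundamental group $\Gamma$ satisfying (1.3) is $p$-unobstructed.*
2. *If $\operatorname{rk}\Gamma>p$, some closed manifold with fundamental group $\Gamma$ satisfying (1.3) is $p$-obstructed.*

The trivial group gives Hajłasz's theorem, and $\Gamma=\mathbb Z^{p+1}$ gives the main theorem of [DVS]. The hypotheses hold for the following groups [E, LS, Mo, Hu, BM].

| $\Gamma$ | $\operatorname{rk}\Gamma$ |
|---|---|
| Gromov hyperbolic | at most $1$ |
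| virtually $\mathbb Z^d$ | $d$ |
| cocompact lattice of a symmetric space of noncompact type or of a Euclidean building | rank of the space |
| mapping class group of a closed surface of genus $g\ge2$ | $3g-3$ |

For example, smooth maps are sequentially weakly dense in $W^{1,2}(\mathbb B^m,\mathcal N)$ whenever $\pi_1(\mathcal N)$ is hyperbolic or is a cocompact lattice in $\mathrm{SL}_3(\mathbb R)$. For each cocompact lattice in $\mathrm{SL}_4(\mathbb R)$, there is a target for which they are not.

### 1.3. Three-dimensional targets and amenability

In dimension three we decide the question for each target separately.

**Theorem 1.2.** *Let $\mathcal N$ be a closed orientable $3$-manifold. If $\mathcal N=\mathcal A\#\mathcal B$, where $\mathcal A$ has Euclidean, Nil or Sol geometry and $\mathcal B\ne\mathbb S^3$, then $\mathcal N$ is $2$-obstructed. Otherwise $\mathcal N$ is $2$-unobstructed. A nonorientable closed $3$-manifold falls in the same case as its orientation cover.*

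These summands $\mathcal A$ are exactly the aspherical ones with amenable fundamental group. The positive half of the theorem holds in all dimensions.

**Theorem 1.3.** *Let $\mathcal N$ be a connected sum of closed orientable $(p+1)$-manifolds, each of which is aspherical with nonamenable fundamental group, is covered by $\mathbb S^{p+1}$, or is $\mathbb S^1\times\mathbb S^p$. Then $\mathcal N$ is $p$-unobstructed.*

Products of a hyperbolic surface with $\mathbb T^{p-1}$ are admissible summands, although they have rank $p+1$. So "some" cannot be replaced by "every" in Theorem 1.1(2). We do not obtain a criterion for arbitrary fundamental groups.

### 1.4. About the proofs

On a fine grid, the singularities of a map form a cocycle with values in $\pi_p(\mathcal N)$. Weak approximation requires a primitive of controlled size, called a *connection*. This viewpoint underlies [PR, B2, DVS, CO]. In Section 2 we show that connections exist if the map sending a $p$-cycle of the universal cover to its class has a bounded additive extension to all $p$-chains. The extension may be random.

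In Section 3 we obtain such an extension as a Neumann series of independent random contractions. The ingredients are Wenger's sub-Euclidean filling phenomenon [We], multiscale deformation as in [BWY], and random partitions as in [NS]. The closest results are those of Lang, Stadler and Urech [LSU] and of Peteranderl [Pe]. The latter proves linear filling inequalities from the rank on, in CAT(0) spaces of finite asymptotic Nagata dimension. We need more than such an inequality, since the filling must depend additively on the cycle.

Section 4 obtains the extension from bounded flows to infinity, in the spirit of Block and Weinberger [BW].

The negative half of Theorem 1.1 uses the logarithmic divergence discovered in [B2, DVS]. Nil and Sol contain no bi-Lipschitz copy of $\mathbb R^3$ and need a different construction. In Section 5 we corrugate a conformal plane at many scales. Each scale adds almost no energy, but adds a fixed amount to the cost of every connection.

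## 2. Connections on grids

### 2.1. Two norms on the homotopy group

Set $n=p+1$. By (1.3), the universal cover $\widetilde{\mathcal N}$ is $(p-1)$-connected, so
$$G:=\pi_p(\widetilde{\mathcal N})=H_p(\widetilde{\mathcal N};\mathbb Z).$$
Lift a smooth triangulation of $\mathcal N$ to $\widetilde{\mathcal N}$. The mass $|c|$ of a chain is the sum of the absolute values of its coefficients.

For $\alpha\in G$, let $|\alpha|$ be the least mass of a simplicial cycle in $\alpha$. Let $\|\alpha\|$ be the infimum of the energies of Lipschitz maps $\mathbb S^p\to\widetilde{\mathcal N}$ in $\alpha$. Both are invariant under deck transformations. We use three standard constructions.

*Insertion.* A Lipschitz map on a $p$-cell can be changed in an arbitrarily small ball so as to add $\alpha$ to its relative homotopy class, at an energy cost of at most $\|\alpha\|+\varepsilon$. This follows from conformal invariance and the vanishing $p$-capacity of points. In particular, $\|\cdot\|$ is subadditive.

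*Deformation* [FF]. Project radially from a random point in the middle of each simplex of dimension greater than $p$, and then record the degree at a random point of each $p$-simplex. This assigns almost surely to a Lipschitz $p$-chain $c$ a simplicial chain $Tc$. The assignment is additive, preserves the homology classes of cycles, and satisfies
$$\mathbb E|Tc|\le C\operatorname{vol}(c).\tag{2.1}$$

*Homogeneous extension* [B1, HL2]. Let $K$ be a cubical grid of mesh $h$ on an $m$-manifold. Let $P\colon K\to K^p$ be the composition of the radial retractions from the centres of the cells of dimension $m,\dots,p+1$. For Lipschitz $f\colon K^p\to\mathcal N$,
$$\mathcal E(f\circ P)\le Ch^{m-p}\int_{K^p}|Df|^p.\tag{2.2}$$

If $f$ extends continuously to $K$, then $f\circ P$ is a strong limit of smooth maps. Indeed, take a Lipschitz extension $F$. Define $P_\varepsilon$ as the identity on $K^p$, and inductively on each higher cell, identified with $[-1,1]^j$, by
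$$P_\varepsilon(x)=\min(1,|x|_\infty/\varepsilon)\,P_\varepsilon(x/|x|_\infty).$$
Since $j>p$, the energy of $P_\varepsilon$ on $\{P_\varepsilon\ne P\}$ tends to zero. The Lipschitz maps $F\circ P_\varepsilon$ therefore converge strongly to $f\circ P$.

### 2.2. Approximation from a bounded splitting

A *bounded splitting* is a random homomorphism $\rho\colon C_p(\widetilde{\mathcal N})\to G$ such that, almost surely, $\rho(z)=[z]$ for every cycle $z$, and such that $\sup_\tau\mathbb E\|\rho(\tau)\|<\infty$, where $\tau$ ranges over the $p$-simplices. No equivariance is required.

**Proposition 2.1.** *If $\widetilde{\mathcal N}$ has a bounded splitting, then $\mathcal N$ is $p$-unobstructed.*

*Proof.* Let $\mathcal M$ be closed and satisfy (1.2), and let $u\in W^{1,p}(\mathcal M,\mathcal N)$. We may assume $m=\dim\mathcal M>p$, since otherwise smooth maps are strongly dense. Constants may depend on $u$, but not on $h$.

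*Step 1: choice of grids.* Identify $\mathcal M$, by a bi-Lipschitz map, with a union $K_1$ of faces of a cube $[0,1]^N$. For this, project the standard realization of a triangulation radially onto $\{\max_i x_i=1\}$. For $1/h\in\mathbb N$, let $K_h$ be the subdivision of mesh $h$. For a cell $\sigma$ of $K_h$, let $\Delta(\sigma)$ be the smallest cell of $K_1$ containing it, and put
$$\omega(\sigma)=h^{\dim\Delta(\sigma)-\dim\sigma}.$$

We use two facts from [HL2, §§3–4].

- Compose $u$ with a generic member of a suitable family of diffeomorphisms close to the identity. Then its restrictions to all cells are in $W^{1,p}$, with matching traces. The mean of $\int_\sigma|Du|^p$ over the family is at most $Ch^{\dim\sigma}$.
- For such a choice, $u|_{K_h^p}$ is a limit of Lipschitz maps $f\colon K_h^p\to\mathcal N$, in $W^{1,p}$ of every cell. The convergence is thus uniform on $K_h^{p-1}$.

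By Fatou's lemma we can fix the diffeomorphism so that, along a sequence $h\to0$,
$$\sum_{\sigma\in K_h}\omega(\sigma)\int_\sigma|Du|^p\le C.\tag{2.3}$$
Let $P_h$ be the retraction associated with $K_h$. The Poincaré and trace inequalities on cells give $\|u\circ P_h-u\|_{L^p}\le Ch$.

By (1.2), there is a Lipschitz map $F\colon\mathcal M\to\mathcal N$, independent of $h$, that is uniformly close to $u$ on $K_1^{p-1}$. For each $h$, choose $f$ as above, as close to $u$ as we wish. On a $p$-cell $\Delta$ of $K_1$, the maps $f$ and $F$, together with the short homotopy between them on $\partial\Delta$, form a sphere of energy at most $C$. Insert the opposite class into $f$ on $\Delta$. We then have
$$f|_{K_1^p}\simeq F|_{K_1^p},\qquad\sum_{\dim\sigma=p}\omega(\sigma)\int_\sigma|Df|^p\le C.\tag{2.4}$$

*Step 2: local connections.* Let $S(q)=[f|_{\partial q}]$ be the obstruction cocycle on the $n$-cells of $K_h$. Its coefficients lie in the local system $\pi_p(\mathcal N,f(x))$.

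For a closed cell $\Delta$ of $K_1$, the complex $K_h^p\cap\Delta$ is simply connected. A lift $\tilde f$ identifies the local system there with $G$, and the norms do not depend on the lift. Each computation below takes place within one such cell.

Set $W_\Delta(\sigma)=\rho(T\tilde f_*\sigma)$, with $\rho$ and $T$ independent. By (2.1) and (2.4), some realization satisfies
$$W_\Delta\circ\partial=S\ \text{ on }\Delta,\qquad\sum_{\sigma\subset\Delta}\omega(\sigma)\|W_\Delta(\sigma)\|\le C.\tag{2.5}$$

*Step 3: gluing.* On the subdivided interval $[0,1]$, define a chain map $\Pi$ as follows. It fixes the vertex $0$ and sends all other vertices to $1$. It sends the edge $[0,h]$ to $[0,1]$ and kills the other edges. Let $H$ send a vertex $v\ne0$ to $-[v,1]$ and kill all other cells. Then $\partial H+H\partial=1-\Pi$.

On $[0,1]^N$ use $\Pi^{\otimes N}$ and $\sum_i\Pi^{\otimes(i-1)}\otimes H\otimes1^{\otimes(N-i)}$, with the usual signs. We again call them $\Pi$ and $H$. They satisfy the same identity and preserve every face.

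Let $\Delta'\subset\Delta$ be cells of $K_1$. Counting in each coordinate, a given $p$-cell $\sigma'\subset\Delta'$ occurs in the chains $\Pi\sigma$, $\sigma\subset\Delta'$, with total multiplicity at most $h^{\dim\Delta(\sigma')-\dim\Delta'}$. For the chains $He$, where $e\subset\Delta'$ has dimension $p-1$, the bound has an extra factor $C/h$. Hence (2.5) gives
$$\sum_{\sigma\subset\Delta'}\|W_\Delta(\Pi\sigma)\|\le Ch^{p-\dim\Delta'},\qquad
\sum_{e\subset\Delta'}\|W_\Delta(He)\|\le Ch^{p-1-\dim\Delta'}.\tag{2.6}$$

Define
$$b(e)=W_{\Delta(e)}(He),\qquad W=S\circ H+b\circ\partial.$$
For an $n$-cell $q$, the chain $\Pi q$ is zero or a whole $n$-cell of $K_1$. By (2.4), $S(\Pi q)=0$. Thus
$$W(\partial q)=S(q-\Pi q-\partial Hq)=S(q).$$
Moreover $W(\Delta)=0$ for each $p$-cell $\Delta$ of $K_1$, because $H$ kills every cell $\sigma$ with $\dim\sigma=\dim\Delta(\sigma)$.

For a $p$-cell $\sigma$, with $\Delta=\Delta(\sigma)$, we have $S(H\sigma)=W_\Delta(\partial H\sigma)$. Therefore
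$$W(\sigma)=W_\Delta(\sigma)-W_\Delta(\Pi\sigma)+\sum_{e\subset\partial\sigma\cap\partial\Delta}\pm\,(W_{\Delta(e)}-W_\Delta)(He).$$
The cells $e$ in this sum lie in cells of $K_1$ of dimension at most $m-1$. So (2.5) and (2.6) give
$$\sum_\sigma\|W(\sigma)\|\le Ch^{p-m}.$$

*Step 4: conclusion.* Insert $-W(\sigma)$ in each $p$-cell $\sigma$. The resulting map $f'$ extends to $K_h^{p+1}$, and it is homotopic to $F$ on $K_1^p$. By cellular approximation, $K_h^p$ deforms into $K_1^p$ within $K_h^{p+1}$. Hence $f'\simeq F|_{K_h^p}$, and $f'$ extends to $\mathcal M$.

It follows that $f'\circ P_h$ is a strong limit of smooth maps. By (2.2), its energy is at most $C$. It is arbitrarily close to $u\circ P_h$ in $L^p$ when the insertions are made in small enough balls. Letting $h\to0$ gives $u\in H_W^{1,p}$. ∎

### 2.3. Connections from weak approximation

The uniform boundedness principle ([HL3, Theorem 9.6] and [MVS], in the form given in [DVS, §3.5]) says the following. If $m>p$ and $\mathcal E_{\rm rel}/\mathcal E$ is unbounded on $H_W^{1,p}(\mathbb B^m,\mathcal N)$, then some map in $W^{1,p}(\mathbb B^m,\mathcal N)\setminus H_W^{1,p}$ has constant trace. Such a map can be placed in a chart of any $m$-manifold.

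The next argument adapts [DVS, Proposition 4.2].

**Proposition 2.2.** *Suppose that $\mathcal N$ is not $p$-obstructed. There is $C$ such that, for every regular grid $K$ on an $n$-cube and every Lipschitz $f\colon K^p\to\widetilde{\mathcal N}$, some cochain $W\in C^p(K;G)$ satisfies*
$$W(\partial q)=[f|_{\partial q}]\ \text{ for all $n$-cells }q,\qquad\sum_\sigma|W(\sigma)|\le C\int_{K^p}|Df|^p.$$

*Proof.* The principle gives $\mathcal E_{\rm rel}\le C\mathcal E$ on $H_W^{1,p}(\mathbb B^m,\mathcal N)$ for some $m\ge n$. Adding dummy variables, slicing and scaling, we get the same bound on all $n$-cubes.

Scale the mesh to $1$, extend $f$ by reflections to the tripled cube, and put $u=f\circ P$. The projection of $u$ to $\mathcal N$ belongs to $H_W^{1,p}$. Indeed, on a cube the obstruction cocycle has a primitive, and we can insert its opposite in shrinking balls. This projection is therefore an almost everywhere limit of smooth maps $u_k$ with $\mathcal E(u_k)\le CA$, where $A=\int_{K^p}|Df|^p$.

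By Fubini and Fatou, we can choose $a\in(0,1/4)^n$ and a subsequence with two properties. The energies of $u$ and $u_k$ on $K^p+a$ and on $K^{p-1}+a$ are at most $CA$, and the convergence holds almost everywhere on $K^{p-1}+a$. By Morrey's embedding it is uniform there. That skeleton is connected, so suitable lifts $\tilde u_k$ converge uniformly to $u$ on it.

Let $W(\sigma)$ be the class of the cycle formed by $u|_{\sigma+a}$, $-\tilde u_k|_{\sigma+a}$ and the short geodesic homotopy on $\partial\sigma+a$. The volume of this homotopy tends to zero, so (2.1) gives the estimate for large $k$.

In the sum over the faces of $q$, the homotopies cancel and $\tilde u_k$ contributes zero. The only singularity of $u$ in $q+a$ is the centre of $q$. Hence $W(\partial q)=[f|_{\partial q}]$. ∎

## 3. Targets with a combable fundamental group

Let $\Gamma$ be as in Theorem 1.1. Let $Z$ be a $(p-1)$-connected simplicial complex of dimension $p$ on which $\Gamma$ acts freely and cocompactly. Such a complex exists because combable groups are of type $F_\infty$ [E, Chapter 10]. Give $Z$ the length metric with regular unit simplices. Write $V$ for its vertex set and $\mathcal Z=H_p(Z)$ for its group of $p$-cycles.

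### 3.1. Straightening and coarsening

**Lemma 3.1.** *Let $1\le k\le n$ and let $R\ge1$ be an integer. Every $L$-Lipschitz map $f\colon\partial[0,R]^k\to Z$ has a $C(L)$-Lipschitz extension to the $p$-skeleton of the unit grid of $[0,R]^k$.*

*Proof.* For $R=1$ and $k\le p$, this follows from the connectivity of $Z$, cocompactness and the Arzelà–Ascoli theorem.

In general, transport the combing to $V$, with base point near the image of $f$. Centre the cube at $0$ and put $t=2|x|_\infty/R$. Send an interior grid vertex $x$ to
$$c\big(v,\lfloor C(L)R\,(2t-1)_+\rfloor\big),$$
where $v$ is a vertex nearest to $f(x/t)$. For $t\le1/2$ this is the base point. Adjacent grid vertices, including those on the boundary, now have images at bounded distance. Extend cell by cell using the case $R=1$. ∎

Let $\mathcal C_k$ be the group of oriented $k$-chains of the full simplex on $V$. It contains $C_k(Z)$. By Lemma 3.1 and induction on dimension, there is a retraction $\theta$ of the $p$-skeleton of the full simplex onto $Z$ that is $C\operatorname{diam}(s)$-Lipschitz on each simplex $s$. Here $\operatorname{diam}(s)$ is the diameter of its vertex set in $Z$. The induced map $\theta_*$ sends $p$-cycles to $\mathcal Z$ and is the identity on $\mathcal Z$. Put
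$$\kappa=\theta_*\partial\colon\mathcal C_n\to\mathcal Z.$$
This map is onto, since the full simplex is acyclic.

Let $s$ be an $n$-simplex of diameter at most $R$. By Lemma 3.1,
$$\kappa s=f_*\partial[0,R]^n=\sum_q f_*\partial q,\tag{3.1}$$
where $f$ is $C$-Lipschitz on the $p$-skeleton of the unit grid and $q$ runs over the unit cubes. In particular $|\kappa s|\le CR^p$. Each cycle $f_*\partial q$ is supported in the image of $f$, and its mass and diameter are at most a constant $r_0$.

Call a cycle *elementary* if its mass and diameter are at most $r_0$. Let $\mathcal F$ be the free abelian group on the elementary cycles, with the natural map $d\colon\mathcal F\to\mathcal Z$. Put $\operatorname{Fill}(z)=\min\{|a|:da=z\}$. By (3.1), $d$ is onto and
$$\operatorname{Fill}(\kappa s)\le C\operatorname{diam}(s)^n.\tag{3.2}$$

**Lemma 3.2.** *For $r\ge1$ there is a random map $\phi_r\colon V\to V$ that moves points by at most $Cr$ and satisfies, for bounded $E\subset V$ and $1\le k\le n$,*
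$$\mathbb P\big(\#\phi_r(E)>k\big)\le C(\operatorname{diam}E/r)^k.$$
*One can take $\phi_1=\mathrm{id}$.*

*Proof.* Cover $V$ by sets $U_i$ of diameter at most $Cr$, with boundedly many meeting each ball of radius $2r$. Pick $v_i\in U_i$, and let the $\xi_i$ be independent and uniform in $[0,r]$. Set $\phi_r(v)=v_i$, where $i$ minimizes $\operatorname{dist}(v,U_i)+\xi_i$. This index satisfies $\operatorname{dist}(v,U_i)\le r$.

We may assume $\delta=\operatorname{diam}E\le r$, so that only boundedly many indices can be selected on $E$. Fix $v\in E$. If $k+1$ given indices are all selected on $E$, the corresponding numbers $\operatorname{dist}(v,U_i)+\xi_i$ lie within $2\delta$ of each other. This has probability at most $(4\delta/r)^k$.

For $r=1$ the identity works, because $V$ is uniformly discrete. ∎

A map $V\to V$ acts on chains, simplices with a repeated vertex being zero. Fix an order on $V$. Two maps $\phi,\phi'$ are then chain homotopic, $\phi-\phi'=\partial\mathsf P+\mathsf P\partial$, through the prism operator
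$$\mathsf P[v_0,\dots,v_k]=\sum_i(-1)^i[\phi'v_0,\dots,\phi'v_i,\phi v_i,\dots,\phi v_k].\tag{3.3}$$

**Lemma 3.3.** *If $z\in\mathcal Z$ and $r$ is a power of $2$, then $\mathbb E\operatorname{Fill}(z-\theta_*\phi_rz)\le Cr|z|$.*

*Proof.* Take the maps $\phi_{2^j}$ independent, and apply (3.3) to $\phi=\phi_{2^j}$ and $\phi'=\phi_{2^{j+1}}$. For a $p$-simplex of $Z$, the $i$th term has diameter at most $C2^j$. It is nonzero with probability at most $C2^{-ji}2^{-j(p-i)}=C2^{-jp}$.

By (3.2), the expected filling of $\theta_*\phi z-\theta_*\phi'z=\kappa\mathsf Pz$ is at most $C2^j|z|$. Sum over $2^j<r$. ∎

### 3.2. The splitting at and above the rank

We first prove the version of Wenger's sub-Euclidean inequality that we need.

**Lemma 3.4.** *If $\operatorname{rk}\Gamma\le p$, then $\sup\{\operatorname{Fill}(\kappa s):\operatorname{diam}s\le R\}=o(R^n)$.*

*Proof.* Otherwise there are $R_i\to\infty$ and cycles $z_i=\kappa s_i$ with $\operatorname{diam}s_i\le R_i$ and $\operatorname{Fill}(z_i)\ge cR_i^n$. Let $f_i$ be as in (3.1). Coning each elementary cycle from one of its vertices, we write $z_i=\partial c_i$, where the simplices of $c_i$ have diameter at most $r_0$ and vertices in the image of $f_i$.

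After rescaling by $R_i$, the maps $f_i$ have a Lipschitz ultralimit $f$ from $[0,1]^n$ to an asymptotic cone of $Z$. By Kirchheim's theorem [Ki], if its image had positive $\mathcal H^n$-measure, $f$ would be bi-Lipschitz on a compact set of positive measure. The rank assumption excludes this.

Given $\varepsilon>0$, the image of $f$ is therefore covered by finitely many balls with radii $t_j>0$ satisfying $\sum t_j^n<\varepsilon$. The $f_i$ are uniformly Lipschitz. So for arbitrarily large $i$ there are balls of radii $3t_jR_i$ in $Z$ such that each simplex of $c_i$ has all its vertices in one of them.

Fix $\delta>0$ and take a power of two $r\in[\delta R_i,2\delta R_i]$. By Lemma 3.2, with probability at least $1-C\varepsilon/\delta^n$, the map $\phi_r$ takes at most $n$ values on each ball. In that event $\phi_rc_i=0$, and hence $\phi_rz_i=0$.

Choose $\varepsilon$ so that this probability is at least $1/2$. Lemma 3.3 gives $\operatorname{Fill}(z_i)\le C\delta R_i^n$, a contradiction for small $\delta$. ∎

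*Proof of Theorem 1.1(1).* Take for $Z$ the $p$-skeleton of $\widetilde{\mathcal N}$. Choose a homomorphism $\psi\colon\mathcal C_n\to\mathcal F$ with $d\psi=\kappa$ and $|\psi s|=\operatorname{Fill}(\kappa s)$ for each simplex $s$. Let $\mathsf C\colon\mathcal F\to\mathcal C_n$ cone each elementary cycle from one of its vertices, so that $\partial\mathsf C=d$.

With $\mathsf P$ the prism operator between $\mathrm{id}$ and $\phi_r$, define
$$\Phi=\psi\phi_r\mathsf C\colon\mathcal F\to\mathcal F,\qquad
\bar\Phi=\theta_*\phi_r\colon\mathcal Z\to\mathcal Z,\qquad
A=\psi\mathsf P\colon C_p(Z)\to\mathcal F.$$
These maps satisfy
$$d\Phi=\bar\Phi d,\qquad dAz=z-\bar\Phi z\quad\text{for }z\in\mathcal Z.\tag{3.4}$$

For a generator $e$ of $\mathcal F$, the chain $\mathsf Ce$ has mass at most $r_0$, and its simplices have diameter at most $r_0$. Each of them survives $\phi_r$ with probability at most $Cr^{-n}$, and its image then has diameter at most $Cr$. By Lemma 3.4, $\mathbb E|\Phi e|\le Cr^{-n}o(r^n)$, uniformly in $e$. We fix $r$ so large that
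$$\mathbb E|\Phi a|\le\tfrac12|a|\quad\text{for all }a\in\mathcal F.\tag{3.5}$$
By (3.2), $|A\tau|\le C$ for every $p$-simplex $\tau$ of $Z$.

Take independent copies $(\Phi_k,\bar\Phi_k,A_k)$ and set
$$B=\sum_{k\ge1}\Phi_1\cdots\Phi_{k-1}A_k .$$
By (3.5), the $k$th term applied to $\tau$ has expected mass at most $C2^{-k}$. Masses are integers, so almost surely the sum is finite on every simplex. Moreover $\mathbb E|B\tau|\le C$.

Let $z=da$ be a cycle. By (3.4), the $k$th partial sum of $dBz$ telescopes to
$$z-\bar\Phi_1\cdots\bar\Phi_kz=z-d\,\Phi_1\cdots\Phi_ka.$$
By (3.5), this almost surely equals $z$ for large $k$. Since $\mathcal Z$ is countable, almost surely $dB=\mathrm{id}$ on $\mathcal Z$.

There are finitely many elementary cycles modulo $\Gamma$, so $\|[da]\|\le C|a|$ for $a\in\mathcal F$. Hence $\rho(c)=[dBc]$ is a bounded splitting, and Proposition 2.1 applies. ∎

### 3.3. The obstruction below the rank

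*Proof of Theorem 1.1(2).* Embed $Z/\Gamma$ in $\mathbb R^{2p+3}$, and let $\mathcal N$ be the boundary of a smooth regular neighbourhood. By general position, the projection $\mathcal N\to Z/\Gamma$ is $(p+2)$-connected. Thus $\pi_1(\mathcal N)=\Gamma$ and (1.3) holds. The projection also has a homotopy right inverse. We obtain Lipschitz maps $Z\to\widetilde{\mathcal N}\to Z$ that identify $G$ with $\mathcal Z$, with equivalent mass norms.

A subset of $\mathbb R^k$ of positive measure, with $k\ge n$, contains a homothetic copy of $\{0,\dots,N\}^n$ for every $N$. Since $\operatorname{rk}\Gamma\ge n$, there is therefore a constant $L$ with the following property. For each $N$ and for arbitrarily large integers $\lambda$, the grid $\lambda\{0,\dots,N\}^n$ has an $L$-bi-Lipschitz embedding in $Z$.

Put $R=N\lambda$. Apply Lemma 3.1 to the cells of side $\lambda$, in order of increasing dimension. This extends the embedding to a $C$-Lipschitz map $f$ on the $p$-skeleton of the unit grid of $[0,R]^n$. Extend the inverse of the embedding to a $C$-Lipschitz map $\pi\colon Z\to\mathbb R^n$. Then $|\pi(f(x))-x|\le C\lambda$, with $C$ independent of $N$.

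Define the enclosed volume
$$\ell(z)=\int_{\pi_*z}x_1\,dx_2\wedge\dots\wedge dx_n.$$
The Euclidean isoperimetric inequality gives $|\ell(z)|\le C|z|^{n/p}$. The linear homotopy from $\pi\circ f$ to the identity gives
$$\ell(f_*\partial[0,R]^n)\ge R^n-C\lambda R^p\ge R^n/2,$$
once $N$ is fixed large enough.

Suppose that $\mathcal N$ is not $p$-obstructed. Let $W$ be given by Proposition 2.2 and put $w=\ell\circ W$. Then
$$|w(\partial q)|\le C,\qquad\sum_qw(\partial q)\ge R^n/2,\qquad\sum_\sigma|w(\sigma)|^{p/n}\le CR^n.\tag{3.6}$$

For an integer $r$, cut the cube along the hyperplanes $x_i\equiv a\pmod r$. Each resulting box $D$ has $|w(\partial D)|\le Cr^n$, and hence
$$|w(\partial D)|\le C\sum_{\sigma\subset\partial D}\min(|w(\sigma)|,r^n).$$
If $r\le cR$ with $c$ small, the boxes touching the boundary of the cube contribute at most $R^n/4$ to $\sum_q w(\partial q)$. Sum over the other boxes and average over $a\in\{0,\dots,r-1\}$. This gives
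$$R^n\le\frac Cr\sum_\sigma\min(|w(\sigma)|,r^n).$$

Now sum over the powers of two $r\le cR$. Since $\sum_r r^{-1}\min(t,r^n)\le Ct^{p/n}$, we get
$$R^n\log(cR)\le C\sum_\sigma|w(\sigma)|^{p/n}.$$
This contradicts (3.6) as $\lambda\to\infty$. ∎

## 4. Connected sums with nonamenable summands

Suppose that $\mathcal N$ is oriented and has dimension $n$. A simplicial $p$-cycle $z$ in $\widetilde{\mathcal N}$ is then a $1$-cocycle on the dual complex. Since $\widetilde{\mathcal N}$ is simply connected, $z$ is the jump of an integer-valued function $\varphi_z$ on the $n$-simplices, unique up to a constant. The cycle is a boundary exactly when $\varphi_z$ can be chosen with finite support.

*Proof of Theorem 1.3.* Cut $\mathcal N$ along the connected-sum spheres and along one sphere in each summand $\mathbb S^1\times\mathbb S^p$. Take these spheres to be subcomplexes. Their lifts cut $\widetilde{\mathcal N}$ into a tree of pieces. Each piece is obtained by removing balls from $\mathbb S^n$ or from the contractible universal cover of an aspherical summand. In particular (1.3) holds.

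The dual graph of a noncompact piece $\mathcal P$ is quasi-isometric to the fundamental group of the summand. It therefore has one end. By nonamenability, it satisfies $\#F\le C\,\#\partial F$ for all finite vertex sets $F$.

By the integral max-flow min-cut theorem, all the vertices of a finite set can be joined to its complement by simple paths that use each edge boundedly often. A diagonal argument gives a simple infinite ray from every vertex of the graph, with each edge still used boundedly often. In a compact piece, join every vertex to a fixed base vertex instead.

For each lifted sphere $S$, choose a dual edge crossing it from one adjacent piece $\mathcal P_S^-$ to the other, $\mathcal P_S^+$. Prolong this edge at both ends by the chosen paths, obtaining a path $\ell_S$. Orient $S$ so that $S\cdot\ell_S=1$, where the dot denotes the intersection number. Set
$$\rho(c)=\sum_S(c\cdot\ell_S)\,[S].$$
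Each $p$-simplex is crossed by boundedly many of the paths, so $\|\rho(\tau)\|\le C$.

Let $z$ be a cycle. Let $\varphi_z(\mathcal P)$ denote the value of $\varphi_z$ at the end of $\mathcal P$, or at its base vertex if $\mathcal P$ is compact. Then
$$z\cdot\ell_S=\varphi_z(\mathcal P_S^+)-\varphi_z(\mathcal P_S^-).$$
The function $\varphi_z-\sum_{\mathcal P}\varphi_z(\mathcal P)1_{\mathcal P}$ has finite support, and its jump is $z-\sum_S(z\cdot\ell_S)S$. Hence $\rho(z)=[z]$, and Proposition 2.1 applies. ∎

## 5. Analytical obstruction for Euclidean, Nil and Sol summands

In this section $p=2$. Each of the three geometries is a Lie group $L=\mathbb R^2\rtimes\mathbb R$, with product and left-invariant metric
$$(X,y)(X',y')=(X+M(y)^{-1}X',\,y+y'),\qquad|M(y)\,dX|^2+dy^2.$$
The matrix $M(y)$ is, respectively,
$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-y&1\end{pmatrix},\qquad\begin{pmatrix}e^{-y}&0\\0&e^{y}\end{pmatrix}.$$
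In each case the volume form is $dX\,dy$.

**Proposition 5.1.** *If $\mathcal A=\Lambda\backslash L$ and $\mathcal B$ are closed orientable $3$-manifolds, with $\Lambda$ acting by isometries and $\pi_1(\mathcal B)\ne1$, then $\mathcal N=\mathcal A\#\mathcal B$ is $2$-obstructed.*

### 5.1. Homotopy classes as functions of bounded variation

The cover $\widetilde{\mathcal N}$ contains a piece $\mathcal P=L\setminus\bigcup_{\gamma\in\Lambda}\gamma B$, where $B$ is a small ball. Put $S_\gamma=\partial(\gamma B)$. Fix a bounded fundamental domain $\mathcal D\supset B$ for $\Lambda$ with piecewise smooth boundary.

The regions of $\widetilde{\mathcal N}$ beyond the spheres $S_\gamma$ are pairwise disjoint. They are noncompact because $\pi_1(\mathcal B)\ne1$. In each of them choose a simple dual ray starting at $S_\gamma$.

For $\alpha=[z]\in G$, let $\nu_\gamma(\alpha)$ be the limit of $\varphi_z$ along this ray, minus its value at the end of $\mathcal P$. These integers depend only on $\alpha$, are additive in $\alpha$, and vanish for all but finitely many $\gamma$. With the natural orientations, $\nu_\gamma([S_{\gamma'}])=\delta_{\gamma\gamma'}$. Define a function on $L$ by
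$$\nu(\alpha)=\sum_\gamma\nu_\gamma(\alpha)\,1_{\gamma\mathcal D}.$$

For adjacent tiles, $\nu_\gamma-\nu_{\gamma'}$ is the intersection number of $z$ with a line made of the two rays and a path of bounded length. These lines use each dual edge boundedly often. So the total variation of $\nu(\alpha)$ is at most $C|\alpha|$. It follows that, for all $b\in\mathbb R$ and $a>0$,
$$\frac1a\int_{\{b<y<b+a\}}|\nu(\alpha)|\le C|\alpha|,\qquad\int_L|\nu(\alpha)|\le C|\alpha|^{3/2}.\tag{5.1}$$

The first bound comes from integrating along vertical lines. For the second, $\Lambda$ has at least cubic growth, so finitely supported functions on it satisfy $\|\nu\|_{3/2}\le C\|\nabla\nu\|_1$ [CS]. Since the $\nu_\gamma$ are integers, $|\nu_\gamma|\le|\nu_\gamma|^{3/2}$.

### 5.2. Corrugating a conformal plane

Write points of $Q=[0,1]^3$ as $(t,w)$, with $w\in[0,1]^2$. Call a box $D$ *central* if
$$[\tfrac14,\tfrac34]^3\subset D\subset[\tfrac18,\tfrac78]^3.$$
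The boundary of a central box lies in $\Sigma=[\tfrac18,\tfrac78]^3\setminus(\tfrac14,\tfrac34)^3$.

**Lemma 5.2.** *Let $a\ge1$ and $\varepsilon>0$. There are a Lipschitz map $(X,y)\colon Q\to L$ equal to $(w,0)$ on $\partial Q$, a finite union $\Omega$ of nonoverlapping boxes, and a function $\mu>0$ constant on each box, such that $F=(\lambda X,y)$ has the following properties for all large $\lambda$.*

1. *On each box of $\Omega$, $F(t,w)=g\cdot(\lambda\mu w,0)$ for some $g\in L$.*
2. *$\big|\int_\Omega\mu^2-1\big|<\varepsilon$ and $\int_{Q\setminus\Omega}|DF|^2<\varepsilon\lambda^2$.*
3. *There is a set $\mathcal V\subset\{0<y<a\}$ of volume at least $ca\lambda^2$, at distance at least $a/3$ from $F(\Sigma)$, on which $\deg(F,D,\cdot)=\pm1$ for every central box $D$. The constant $c>0$ is absolute.*

*Proof.* We first choose a $1$-periodic step function $\zeta$ with values in $[-a,a]$ and a periodic piecewise affine map $\psi\colon\mathbb R\to\mathbb R^2$.

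- In the Euclidean case, $\zeta=\pm a$ on alternate intervals of length $1/2$, and $\psi=0$.
- For Nil, take the same $\zeta$, and $\psi'=(0,\zeta)$.
- For Sol, define $a'$ by $e^{-2a}+e^{-2a'}=2$. Let $\zeta$ equal $a$ and $a'$ on alternate intervals of lengths $e^{-2a}/2$ and $e^{-2a'}/2$. Take $\psi'=(e^{2\zeta}-1,0)$.

In each case $\psi'$ has mean zero, and $\Psi(w)=w+\psi(w_1)$ is a homeomorphism of the plane. On each strip, $M(\zeta)D\Psi$ is a positive multiple of the identity. The strips $\{\zeta=a\}$ are mapped onto a periodic family of strips of density $1/2$.

Let $k$ be a large integer. Let $\zeta_k$ be a periodic Lipschitz function with values in $[-a,a]$, equal to $\zeta$ at distance at least $1/k$ from the jumps. Let $\chi$ be the minimum of $1$ and $k$ times the distance to the complement of $[\frac12,1]\times[0,1]^2$. Set
$$X=w+\chi\,\psi(kw_1)/k,\qquad y=\chi\,\zeta_k(kw_1).$$
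Then $|DX|\le C(a)$ and $|X-w|\le C(a)/k$.

Let $\Omega$ consist of $\{t\le1/2\}$ and of the boxes where $\chi=1$ and $kw_1$ is at distance at least $1/k$ from the jumps. On each of these boxes, $y$ is constant, $\partial_tX=0$, and $M(y)D_wX=\mu I$ for a constant $\mu>0$. This proves (1).

We have $|Q\setminus\Omega|\le C/k$. Also $\mu^2=\det D_wX$ on $\Omega$, and $\int_Q\det D_wX=1$ by the boundary condition. Finally,
$$|DF|^2=\lambda^2|M(y)DX|^2+|Dy|^2.$$
Taking first $k$ and then $\lambda$ large gives (2).

Let $E$ be the part of $[\frac13,\frac23]^2$ lying in the middle halves of the strips $k^{-1}\Psi(\{\zeta=a\})$. For large $k$ its area is at least $1/40$. Suppose that $(t,w)\in\Sigma$ and that $X(t,w)$ lies in a small neighbourhood of $E$. Then $w\in(\frac14,\frac34)^2$. So either $t\le1/4$ and $y=0$, or $t\ge3/4$ and $y=a$.

Put $\mathcal V=\lambda E\times[a/3,2a/3]$. The points just considered are mapped at distance at least $a/3$ from $\mathcal V$. The distance from $\mathcal V$ to the rest of $F(\Sigma)$ tends to infinity with $\lambda$. The upward vertical ray from a point of $\mathcal V$ meets $F|_{\partial D}$ exactly once, transversally, on the face where $t\ge3/4$. This proves (3). ∎

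### 5.3. Iteration and the lower bound

*Proof of Proposition 5.1.* We construct Lipschitz maps $U_j\colon Q\to L$ equal to $(\lambda_jw,0)$ on $\partial Q$. Start with $U_0=(w,0)$ and $\lambda_0=1$.

*Step 1: construction.* Given $U_{j-1}$, consider the compact set of group elements
$$(\lambda_{j-1}w,0)^{-1}\,U_{j-1}(t,w),\qquad(t,w)\in Q.$$
It contracts to the identity within a ball of some radius $d_j$ centred at the identity. Choose
$$a_j\ge2\lambda_{j-1},\qquad a_j/3>d_j+\operatorname{diam}\mathcal D.$$
Let $F_j$ and $\mathcal V_j$ be given by Lemma 5.2, with $a=a_j$, $\varepsilon=8^{-j}$ and a large $\lambda=\lambda_j\ge a_j$.

Pack each box of $\Omega$ with cubes $q=x_q+r_qQ$ of side $r_q=\lambda_{j-1}/(\lambda_j\mu)$. On such a cube,
$$F_j(x_q+r_q(t,w))=g_q\cdot(\lambda_{j-1}w,0)$$
for some $g_q\in L$. Replace this by $g_q\cdot U_{j-1}(t,w)$. The boundary values agree, and the result is $U_j$.

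As $\lambda_j\to\infty$ the cubes exhaust $\Omega$. Also $r_q\lambda_{j-1}^2=\lambda_j^2\int_q\mu^2$. For large $\lambda_j$ we therefore have
$$\sum_qr_q\lambda_{j-1}^2=\vartheta_j\lambda_j^2\quad\text{with }|\vartheta_j-1|\le4^{-j},$$
and
$$\frac{\mathcal E(U_j)}{\lambda_j^2}\le\vartheta_j\,\frac{\mathcal E(U_{j-1})}{\lambda_{j-1}^2}+4^{-j}.$$
Hence, with $C$ independent of $J$,
$$\mathcal E(U_J)\le C\lambda_J^2.\tag{5.2}$$
For each $1\le j\le J$, there is also a family $\mathcal Q_j$ of nonoverlapping cubes on which $U_J$ is a rescaled copy of $U_j$, left-translated by some $g_q$. Their sides satisfy
$$\sum_{q\in\mathcal Q_j}r_q\lambda_j^2=\vartheta_{j+1}\cdots\vartheta_J\,\lambda_J^2\ge\tfrac12\lambda_J^2.\tag{5.3}$$

By the choice of $d_j$, the map $U_j$ is homotopic to $F_j$ through maps that stay within distance $d_j$ of $F_j$. Lemma 5.2(3) then shows that, for every central box $D$,
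$$\deg(U_j,D,\cdot)=\pm1\quad\text{within distance }\operatorname{diam}\mathcal D\text{ of }\mathcal V_j.\tag{5.4}$$

*Step 2: projection to the target.* Fix $J$ and extend $U_J$ by reflection. Take a grid $K$ covering $Q$, with mesh $h$ much smaller than all the sides $r_q$. By Fubini and (5.2), we can translate it so that
$$\int_{K^2}|DU_J|^2\le C\lambda_J^2/h.$$

In each ball $\gamma B$, project radially onto $S_\gamma$ from a point $b_\gamma\notin U_J(K^2)$ of the concentric half ball. Since $|x|^{-2}$ is locally integrable in $\mathbb R^3$, averaging gives points $b_\gamma$ for which the energy grows by a bounded factor. We obtain a Lipschitz map $f\colon K^2\to\mathcal P\subset\widetilde{\mathcal N}$. For every box $D$ of the grid,
$$\nu_\gamma([f|_{\partial D}])=\deg(U_J,D,b_\gamma).\tag{5.5}$$

Suppose that $\mathcal N$ is not $2$-obstructed. Proposition 2.2 gives a connection $W$ for $f$ with
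$$\sum_\sigma|W(\sigma)|\le C\lambda_J^2/h.\tag{5.6}$$

*Step 3: separation of scales.* For $\alpha\in G$, put
$$N_j(\alpha)=\min\Big(\lambda_j^2,\ \sup_b\frac1{a_j}\int_{\{b<y<b+a_j\}}|\nu(\alpha)|\Big).$$
This function is even and subadditive. We claim that
$$\sum_{j=1}^JN_j(\alpha)\le C|\alpha|.\tag{5.7}$$

Recall that $a_{j+1}\ge2\lambda_j\ge2a_j$. The terms with $\lambda_j^2\le|\alpha|$ sum to at most $2|\alpha|$. If $k$ is the first remaining index, its term is at most $C|\alpha|$ by the first bound in (5.1). By the second bound, the later terms sum to at most
$$C|\alpha|^{3/2}/a_{k+1}\le C|\alpha|^{3/2}/\lambda_k\le C|\alpha|.$$
This proves (5.7).

Each $q\in\mathcal Q_j$ contains at least $cr_q/h$ grid boxes $D$ that are central in $q$ and have pairwise disjoint boundaries. By (5.4) and (5.5), $|\nu([f|_{\partial D}])|=1$ on $g_q\mathcal V_j$. This set lies in a horizontal slab of height $a_j$ and has volume at least $ca_j\lambda_j^2$. Therefore
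$$c\lambda_j^2\le N_j(W(\partial D))\le\sum_{\sigma\subset\partial D}N_j(W(\sigma)).$$

Sum over $D$ and $q$, and use (5.3). For every $j$ we get
$$\sum_\sigma N_j(W(\sigma))\ge c\lambda_J^2/h.$$
Summing over $j$ and using (5.7) gives
$$\sum_\sigma|W(\sigma)|\ge cJ\lambda_J^2/h.$$
The constants do not depend on $J$, so this contradicts (5.6) for large $J$. ∎

### 5.4. The classification

*Proof of Theorem 1.2.* We use the following consequences of geometrization [AFW].

- A closed simply connected $3$-manifold is $\mathbb S^3$.
- A closed orientable prime $3$-manifold is aspherical, is covered by $\mathbb S^3$, or is $\mathbb S^1\times\mathbb S^2$.
- A closed aspherical $3$-manifold either has Euclidean, Nil or Sol geometry, or its fundamental group contains a nonabelian free group.

If $\mathcal N=\mathcal A\#\mathcal B$ as in the statement, Proposition 5.1 applies. Otherwise there are two cases. If $\mathcal N$ is aspherical, then $G=0$ and $\rho=0$ is a bounded splitting. If it is not, all its aspherical prime summands have nonamenable fundamental group, and Section 4 gives a bounded splitting. In both cases Proposition 2.1 applies.

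The existence of a bounded splitting and the failure of the estimate in Proposition 2.2 depend only on the triangulated Riemannian manifold $\widetilde{\mathcal N}$. A nonorientable manifold shares it with its orientation cover, which proves the last assertion. ∎
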